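\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\HF}{HF}
\DeclareMathOperator{\CFK}{CFK}
\DeclareMathOperator{\rank}{rank}

\title{Taut foliations from real roots of the Alexander polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The $L$-space conjecture predicts that an irreducible surgery on a knot carries a taut foliation unless its Heegaard Floer homology has minimal rank. We verify this for every surgery on every genus one knot whose Alexander polynomial has a positive real root, that is, every genus one knot with signature zero and non-trivial Alexander polynomial. No diagram, fibration or hyperbolic structure is assumed. As corollaries we obtain taut foliations on every irreducible $3$-manifold that contains the exterior of such a knot with incompressible boundary, and on every irreducible non-trivial surgery on a satellite of such a knot.
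\end{abstract}
\maketitle

\section{Introduction}

The Heegaard Floer homology of a rational homology sphere $Y$ satisfies
\begin{equation}\label{rankbound}
\rank\widehat{\HF}(Y)\geq |H_1(Y;\Z)|,
\end{equation}
and $Y$ is an \emph{$L$-space} when equality holds. An $L$-space has no co-oriented taut foliation~\cite{OSgenus,Bowden,KR}. The $L$-space conjecture of Boyer-Gordon-Watson and Juh\'asz~\cite{BGW,Juhasz} asserts, among other things, the converse for irreducible $Y$: any excess in~\eqref{rankbound} should be accounted for by a foliation. All foliations in this paper are co-oriented and of class $C^0$.

For Dehn surgeries on knots, the Floer theoretic side of this conjecture is well understood. Ozsv\'ath-Szab\'o determined $\CFK^\infty$ for knots with an $L$-space surgery~\cite{OSlens}. Binns did the same for \emph{almost $L$-space knots}, whose large surgeries exceed~\eqref{rankbound} by two, and asked what the $L$-space conjecture should say about such manifolds~\cite{Binns}. Much less is known about how to turn algebraic information into a foliation. For instance, the non-zero coefficients of the Alexander polynomial of a knot with an $L$-space surgery are all $\pm1$~\cite{OSlens}. The conjecture therefore predicts that a single larger coefficient forces taut foliations on all irreducible non-trivial surgeries.

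In this paper we prove a statement of this kind. A genus one knot $K\subset S^3$ has
\[
\Delta_K(t)=-mt+(2m+1)-mt^{-1}
\]
for some $m\in\Z$.

\begin{definition}
A genus one knot is \emph{of real type} if $\Delta_K$ has a positive real root.
\end{definition}

This is equivalent to $m\geq1$, and also to the pair of conditions $\sigma(K)=0$ and $\Delta_K\neq1$. Such a knot has no non-trivial $L$-space surgery, since $2m+1\geq3$. Our main result is the following.

\begin{theorem}\label{main}
Let $K\subset S^3$ be a genus one knot of real type. Then $S^3_r(K)$ admits a taut foliation for every $r\in\Q$.
\end{theorem}

The only almost $L$-space knot of real type is the figure eight knot~\cite{BS,Binns}, for which the conclusion is classical. The content of the theorem is that its conclusion persists with no control on the complement of the Seifert surface, which may be arbitrarily complicated. For example, it covers every slice or amphichiral knot of genus one with non-trivial Alexander polynomial.

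The same construction applies when the knot exterior is glued to something other than a solid torus.

\begin{theorem}\label{gluing}
Let $Y$ be a closed, oriented, irreducible $3$-manifold. Suppose that $Y$ contains the exterior of a genus one knot of real type, with incompressible boundary. Then $Y$ admits a taut foliation.
\end{theorem}

This yields knots of arbitrarily large genus.

\begin{corollary}\label{satellite}
Let $K'$ be a satellite knot, possibly composite, which has a genus one companion of real type. If $r\in\Q$ and $S^3_r(K')$ is irreducible, then $S^3_r(K')$ admits a taut foliation.
\end{corollary}

We compare these results with earlier work. For an arbitrary non-trivial knot, Gabai constructed a taut foliation on the $0$-surgery~\cite{GabaiIII}, and Li-Roberts did so for slopes in some interval about $0$ which depends on the knot~\cite{LR}. Larger ranges of slopes are known under geometric hypotheses. These include fibered knots, by Roberts~\cite{Roberts}; knots with special sutured decompositions and many composite knots, by Delman-Roberts~\cite{DRdiamond,DRcomposite}; $(1,1)$ knots, by Lyu~\cite{Lyu}; and positive braids, by Nie~\cite{Nie}. Massoni-Zung describe the slopes realized by foliations transverse to a fixed flow~\cite{MZ}. Positive real roots of $\Delta_K$ have previously been used on the orderability side of the conjecture, notably by Clay-Rolfsen~\cite{CR} and Gao~\cite{Gao}. We know of no earlier result that produces foliations on all non-trivial surgeries from the genus and the Alexander polynomial alone.

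Here is the idea of the proof. By Burde and de Rham~\cite{Burde,deRham}, a positive root $t$ of $\Delta_K$ gives an action of the knot group on $\R$ by affine maps, in which the peripheral subgroup fixes a point. We realize this action by a lamination which is \emph{disjoint from the boundary} of the knot exterior. It is an affine lamination in the sense of Hatcher-Oertel~\cite{HO}: its transverse measure is multiplied by $t$ on crossing the Seifert surface $S$. Away from $S$ we choose it to be norm minimizing, following Thurston and Oertel~\cite{Thurston,Oertel}. Since the measure is not invariant, there is no global quantity to minimize, and the difficulty is to show that the complement of the lamination is taut where it crosses $S$. In genus one a competing surface can cross $S$ in essentially two ways, and an Euler characteristic identity shows that neither is better than the other. Gabai's theorem on Dehn filling~\cite{GabaiII} then shows that the complement stays taut in all but one filling. The exception has to be $S^3$.

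Our method does not prove the conjecture for all genus one knots, and it does not reach hyperbolic knots of higher genus. We conclude this introduction with the corresponding questions.

\begin{question}\label{qgenus}
Let $K$ be a hyperbolic knot of any genus such that $\Delta_K$ has a positive real root. Does every non-trivial surgery on $K$ admit a taut foliation?
\end{question}

\begin{question}
Does Theorem~\ref{main} hold for non-fibered genus one knots with $m\leq0$?
\end{question}

This paper is organised as follows. In Section~\ref{review} we review the results we need on sutured manifolds and branched surfaces. In Section~\ref{norm} we construct a norm minimizing branched surface in the complement of the Seifert surface. In Section~\ref{closing} we close it up in the knot exterior, and in Section~\ref{tautness} we show that its complement is taut. In Section~\ref{applications} we prove Theorems~\ref{main} and~\ref{gluing} and Corollary~\ref{satellite}.

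\section{A Review of Sutured Manifolds and Branched Surfaces}\label{review}

\subsection{Sutured manifolds}
We use Gabai's conventions~\cite{GabaiI}. In a sutured manifold $(N,\gamma)$, the subsurface $\gamma\subset\partial N$ is a union of annuli and tori. The rest of the boundary is $R=R_+\cup R_-$, co-oriented out of $N$ along $R_+$ and into $N$ along $R_-$. For a surface $Z$, let $\chi_-(Z)$ be the sum of $-\chi$ over the components of $Z$ other than discs and spheres. We call $(N,\gamma)$ \emph{taut} if $N$ is irreducible, and $R$ is incompressible and minimizes $\chi_-$ in its class in $H_2(N,\gamma)$.

\begin{theorem}[{Gabai~\cite[Sections 4 and 5]{GabaiI}}]\label{gabaifol}
Let $(N,\gamma)$ be a connected taut sutured manifold with at least one annular suture. Then $N$ has a foliation which is tangent to $R$, is transverse to $\gamma$, and has no Reeb components on $\gamma$. Every leaf meets a closed transversal or a transverse arc with endpoints on $R$.
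\end{theorem}

On each annular suture this foliation is the suspension of a homeomorphism of the interval. We also use Gabai's theorem that a closed, oriented, irreducible $3$-manifold with $b_1>0$ has a taut foliation~\cite[Theorem 5.5]{GabaiI}.

Let $P$ be a toral component of $\gamma$. An \emph{$I$-cobordism from $P$} is a compact connected submanifold $V\subset N$ with $\partial V=P\sqcup T$, where $T$ is a connected surface in the interior of $N$, and both $H_1(P)$ and $H_1(T)$ inject into $H_1(V)$. Duality forces $T$ to be a torus. Let $N(\alpha)$ denote the Dehn filling of $P$ along the slope $\alpha$.

\begin{theorem}[{Gabai~\cite[Theorem 1.8]{GabaiII}}]\label{gabaifill}
Let $(N,\gamma)$ be a connected taut sutured manifold with at least one annular suture, and let $P$ be a toral component of $\gamma$. If every $I$-cobordism from $P$ is a product, then $(N(\alpha),\gamma\setminus P)$ is taut for all but at most one slope $\alpha$.
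\end{theorem}

Gabai states this for a norm minimizing surface, disjoint from $P$, in a Haken manifold with toral boundary. The version above follows by applying his statement to $R$ in the double of $N$ along $R$, and filling one of the two copies of $P$.

\subsection{Branched surfaces}
A co-oriented branched surface $B$ has a neighborhood $N(B)$ fibered by intervals. Its frontier consists of a horizontal part and a vertical part, and the vertical part runs along the branch curves. Non-negative integer weights on the sectors satisfying the branch equations describe the surfaces carried by $B$. The Euler characteristic and the homology class of a carried surface are linear in its weights. If all the weights are at least two, the surface can be positioned so as to contain the horizontal boundary.

Collapse the fibers of the vertical boundary to points, so that it becomes a union of \emph{cusp curves}. A positive real weight system then determines a measured foliation of the resulting pinched neighborhood. At each cusp curve two sheets of the boundary merge and continue into the interior. By an \emph{inner leaf} we mean the completion of a leaf of the interior which abuts a cusp curve. Splitting along an inner leaf $W$ adds $W\times I$ to the complement.

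\section{The complement of the Seifert surface}\label{norm}

For the rest of the paper $K$ is a genus one knot of real type, $M$ is its exterior, and $P=\partial M$. Let $S$ be a genus one Seifert surface and let $X$ be $M$ cut along $S$. Then $\partial X$ consists of two copies $S_\pm$ of $S$ together with an annulus. The surface $S$ is incompressible, $X$ is irreducible, $\pi_1(X)$ injects into $\pi_1(M)$, and $H_2(X)=0$. We write $\widehat S$ for the torus obtained by capping $S$ with a disc.

In suitable bases the restriction maps
\[
\rho_\pm\colon H^1(X;\Z)\to H^1(S_\pm;\Z)=H^1(S;\Z)
\]
are given by a Seifert matrix and its transpose. Both have determinant $-m\neq0$, so both are isomorphisms over $\R$. The difference $\rho_+-\rho_-$ is an isomorphism over $\Z$. Fix a positive root $t$ of $\Delta_K$ and a non-zero class $z\in H^1(X;\R)$ such that
\begin{equation}\label{eigen}
\rho_+z=t\,\rho_-z.
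\end{equation}
The line spanned by $z$ is rational exactly when $t$ is. We refer to the \emph{rational case} and the \emph{irrational case} accordingly.

\begin{definition}
A co-oriented, properly embedded surface $\Sigma\subset X$ is \emph{admissible} if it has no sphere components, $\partial\Sigma$ lies in the interior of $S_+\cup S_-$, and each of $\Sigma\cap S_\pm$ is a possibly empty union of parallel, coherently co-oriented, non-separating curves. We call $\Sigma\cap S_\pm$ the \emph{traces} of $\Sigma$.
\end{definition}

An admissible surface has no disc components. It is dual to a class $[\Sigma]\in H^1(X;\Z)$, and this class is determined by either trace, since $\rho_\pm$ is injective. Every class has an admissible representative: choose a map $\partial X\to S^1$ with the required traces as a regular level set, extend it over $X$, and discard spheres. Set
\[
x(\zeta)=\min\{-\chi(\Sigma): \Sigma\text{ admissible},\ [\Sigma]=\zeta\}\geq0 .
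\]
Call an admissible surface \emph{minimal} if it attains this minimum and has no closed components. Minimal surfaces exist since $H_2(X)=0$. They are incompressible, since a compression would produce an admissible surface of larger Euler characteristic.

\begin{lemma}\label{seminorm}
The function $x$ extends to a seminorm on $H^1(X;\R)$ which is linear on each of finitely many rational cones covering $H^1(X;\R)$.
\end{lemma}

\begin{proof}
We follow Thurston~\cite{Thurston}. For $k\geq1$, a surface dual to $k\zeta$ is a disjoint union of $k$ surfaces dual to $\zeta$, and these are admissible if the original one is. Hence $x(k\zeta)=|k|x(\zeta)$ for all $k\in\Z$.

It suffices to check the triangle inequality for linearly independent $\zeta_1,\zeta_2$. Choose minimal surfaces $\Sigma_1,\Sigma_2$ for these classes. Their traces on $S_\pm$ have different slopes, so after an isotopy they form a grid of straight lines in $\widehat S_\pm$ which misses the cap. Since both surfaces are incompressible and $X$ is irreducible, we may also arrange that every closed curve of $\Sigma_1\cap\Sigma_2$ is essential in both surfaces, and hence in $X$. Let $B'$ be the branched surface obtained by flattening $\Sigma_1\cup\Sigma_2$ along the intersection, compatibly with the co-orientations.

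We claim that every surface carried by $B'$ is admissible. A sphere carried by $B'$ would contain a curve parallel to a closed curve of $\Sigma_1\cap\Sigma_2$, which is impossible. The traces of a carried surface are positively transverse to a linear flow on $\widehat S_\pm$. They are therefore essential in $\widehat S_\pm$, and they are coherently co-oriented because the flow preserves area. Finally, disjoint non-separating curves in $S$ are parallel. This proves the claim.

Applying the claim to the oriented sum of $\Sigma_1$ and $\Sigma_2$ gives $x(\zeta_1+\zeta_2)\leq x(\zeta_1)+x(\zeta_2)$. A seminorm which takes integer values on the lattice is piecewise linear with rational cones~\cite[Theorem 2]{Thurston}.
\end{proof}

\begin{proposition}\label{branched}
After rescaling $z$, there is a co-oriented branched surface $B\subset X$ with a positive weight system $w$ dual to $z$, such that:
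\begin{enumerate}[label=(B\arabic*)]
\item\label{B1} Every non-empty surface $\Sigma$ carried by $B$ is admissible, has non-empty boundary, and satisfies $-\chi(\Sigma)=x([\Sigma])$.
\item\label{B2} Every closed branch curve of $B$ is essential in $X$.
\item\label{B3} Every compact inner leaf of $(B,w)$ meets $\partial X$.
\end{enumerate}
In the rational case $B$ is a connected minimal surface and $w=1$. In the irrational case $B\cap S_\pm$ is a flattened grid, whose two families of curves have weights $a_1,a_2$ with $a_1/a_2\notin\Q$.
\end{proposition}

\begin{proof}
In the rational case, scale $z$ to be primitive and let $B$ be a minimal surface for $z$. The trace of each component of $B$ is a non-negative multiple of the trace of $B$. So each component is dual to a non-negative multiple of $z$, and this multiple is non-zero as the component has boundary. Primitivity forces $B$ to be connected. Property~\ref{B1} follows from homogeneity of $x$, and the other two properties are vacuous.

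In the irrational case $z$ lies in the interior of a cone on which $x$ is linear. Write $z=a_1\zeta_1+a_2\zeta_2$, where $\zeta_1,\zeta_2$ are integral classes in this cone and $a_1,a_2>0$. Then $a_1/a_2$ is irrational. Form $B'$ from $\Sigma_1$ and $\Sigma_2$ as in the proof of Lemma~\ref{seminorm}. Its closed branch curves are essential in $X$.

Let $\Sigma$ be carried by $B'$. For large $k$ there is another carried surface $\Sigma^*$ such that the weights of $\Sigma$ and $\Sigma^*$ add up to those of $k\Sigma_1+k\Sigma_2$. Both are admissible, so
\[
x(k\zeta_1+k\zeta_2)=-\chi(\Sigma)-\chi(\Sigma^*)\geq x([\Sigma])+x([\Sigma^*])\geq x(k\zeta_1+k\zeta_2).
\]
Hence $-\chi(\Sigma)=x([\Sigma])$.

Consider the non-negative real weight systems on $B'$ which agree with $a_1\Sigma_1+a_2\Sigma_2$ along $\partial X$. They are all dual to $z$. Choose one, $w$, of least total weight, and pass to its support. This carries no closed surface, for otherwise we could subtract a small multiple of that surface from $w$. Finally, split along the finitely many compact inner leaves which are disjoint from $\partial X$. Neither operation changes the boundary, enlarges the set of carried surfaces, or creates closed branch curves. The result is $B$.
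\end{proof}

\section{Closing up the branched surface}\label{closing}

Let $N_X$ be the closure of $X\setminus N(B)$. Write $R_\pm^X$ for the two parts of the horizontal boundary of $N(B)$, with signs as seen from $N_X$. We call the components of $N_X\cap S_\pm$ \emph{faces}. On each of $S_\pm$ exactly one face contains $\partial S$, and we call it \emph{distinguished}.

Every face has one side on $R^X_+$ and one side on $R^X_-$. In the irrational case a face is a rectangle whose other two sides lie on the vertical boundary, except that a distinguished face also has an open disc removed. In the rational case a face is an annulus, except that a distinguished face is a pair of pants.

Let $U_X$ be the pinched neighborhood of $B$, with the measured foliation given by $w$. We now reglue $S_+$ to $S_-$ so that this foliation closes up. Some faces will be \emph{matched}, that is, glued to a face on the other side. Each unmatched face will be collapsed by identifying its side on $R^X_+$ with its side on $R^X_-$.

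\subsection{The irrational case}
Temporarily collapse every face in $\widehat S_\pm$, including the capped distinguished one, to an arc. We call these arcs \emph{slits}. The result is a torus with a non-singular measured foliation in the irrational class $\rho_\pm z$. Such a foliation is isotopic to a linear one, and its leaves are lines.

Each leaf contains at most one slit. Indeed, in the universal cover the faces are indexed by $(i,j)\in\Z^2$, and a primitive of the transverse measure takes the value $a_1i+a_2j$ on the corresponding slit. These values are all distinct.

By~\eqref{eigen} and $t>0$, there is a homeomorphism between the two tori which induces the identity on homology and preserves the co-oriented foliations. After a translation and an isotopy along finitely many leaves, we may assume that:
\begin{itemize}
\item it identifies the two distinguished slits;
\item whenever it takes a leaf containing a slit to a leaf containing a slit, it identifies those two slits.
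\end{itemize}
We reopen the slits which are identified, and declare the corresponding faces to be matched. We extend the homeomorphism over these faces, preserving the caps.

\subsection{The rational case}
Here $\rho_+z=ay$ and $\rho_-z=by$, for a primitive class $y$ and positive integers $a,b$. Since $(\rho_+-\rho_-)z$ is primitive, $|a-b|=1$. We match only the distinguished faces.

After collapsing the other faces, $U_X=B\times[0,1]$ meets each of $S_\pm$ in an annulus foliated by circles. Parametrize the circles by $u\in[0,1]$, in the direction of the co-orientation. We do this so that the level $B\times\{h\}$ meets $S_+$ in the circles $u=(i+h)/a$ for $0\leq i<a$, and meets $S_-$ in the circles $u=(j+h)/b$ for $0\leq j<b$. We glue by a homeomorphism which induces the identity on homology and preserves $u$. The collapsed faces lie at $u=i/a$ and $u=j/b$ with $0<i<a$ and $0<j<b$, so no two of them are identified.

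\subsection{The result}
A mapping class of a once-punctured torus is determined by its action on homology, up to twisting about the boundary. So in both cases the glued manifold is $M$. The image of $U_X$ is a compact set $U$ in the interior of $M$. It has a co-oriented foliation which is tangent to its boundary away from finitely many cusp curves.

Let $N$ be obtained from $N_X$ by gluing the matched faces. It is the complement of $U$, with the cusp curves thickened back to annuli. It is a sutured manifold in which $R_\pm$ is the image of $R^X_\pm$. The annular sutures are made of the vertical boundary of $N(B)$ and the unmatched faces, and $P$ is a toral suture.

\begin{lemma}\label{properties}
The following hold.
\begin{enumerate}[label=(\alph*)]
\item\label{Pa} $U$ is connected and contains an essential closed curve of $S$.
\item\label{Pb} No closed surface in $U$ is tangent to the foliation. In particular $R_\pm$ has no closed components.
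\item\label{Pc} Every inner leaf of $U$ is non-compact.
\item\label{Pd} $\chi(R_+)=\chi(R_-)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For~\ref{Pa}, note that $U\cap S$ is connected and contains a non-separating curve. Each component of $B$ carries a surface, so it meets $\partial X$ by~\ref{B1}.

For~\ref{Pb}, cutting such a surface along $S$ gives a surface carried by $B$, whose class $\zeta$ satisfies $\rho_+\zeta=\rho_-\zeta$. Hence $\zeta=0$. An admissible surface in the zero class has no boundary, which contradicts~\ref{B1}.

For~\ref{Pc}, let $W$ be an inner leaf. In the irrational case, if $W$ is disjoint from $S$ then it is non-compact by~\ref{B3}. Otherwise $W\cap S$ contains a ray, because after gluing each leaf of the torus still contains at most one slit. So $W$ is again non-compact.

In the rational case we may suppose by symmetry that $W$ abuts the cusp at $u=i/a$. It then crosses $S$ and contains the level $B\times\{h_1\}$, where $h_1$ is the fractional part of $bi/a$. As $a$ and $b$ are coprime, $v_p(h_1)<0$ for some prime $p$ dividing $a$, where $v_p$ is the $p$-adic valuation. Follow $W$ across $S$ repeatedly in the same direction, each time through the circle $u=h_k/a$. We obtain levels $B\times\{h_k\}\subset W$, where $h_{k+1}$ is the fractional part of $bh_k/a$. The valuations $v_p(h_k)$ are negative and strictly decreasing. So these levels are distinct and we never reach a cusp. Hence $W$ is non-compact.

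For~\ref{Pd}, choose a vector field on $M\setminus\operatorname{int}N$ which is positively transverse to the foliation and tangent to the annular sutures. It has no zeros, points inward along $R_+$, and points outward along $R_-$. The Poincar\'e-Hopf theorem, applied to this field and to its negative, gives $\chi(R_+)=\chi(M\setminus\operatorname{int}N)=\chi(R_-)$.
\end{proof}

\section{The complement is taut}\label{tautness}

We first observe that $N$ is irreducible. A sphere in $N$ bounds a ball in $M$, and this ball is disjoint from $U$ by Lemma~\ref{properties}\ref{Pa}.

\begin{definition}
A \emph{competitor} is a surface $Z\subset N$ with the following properties. It has no sphere components, and $\partial Z$ consists of one core curve of each annular suture. Moreover, $Z$ is the frontier of a compact submanifold $Q\subset N$ which contains $R_-$ and is disjoint from $R_+$. We co-orient $Z$ out of $Q$.
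\end{definition}

The torus $P$ is allowed to lie on either side of a competitor. The next proposition is the key step of the paper.

\begin{proposition}\label{key}
Every competitor $Z$ satisfies $\chi(Z)\leq\chi(R_+)=\chi(R_-)$.
\end{proposition}

\begin{proof}
Let $A\subset N$ be the union of the matched faces, and make $Z$ transverse to $A$. We simplify $Z\cap A$ using three moves, each of which adds a piece to $Q$ or removes a piece from it.
\begin{enumerate}
\item If a circle of $Z\cap A$ bounds an innermost disc in $A$, compress $Z$ along the disc and discard any sphere which results.
\item If a circle of $Z\cap A$ and $\partial S$ cobound an annulus in $A$ whose interior misses $Z$, move a neighborhood of the union of this annulus and $P$ to the other side of $Z$. This cuts $Z$ along the circle and inserts an annulus parallel to $P$.
\item If two essential circles of $Z\cap A$ cobound an annulus in $A$ whose interior misses $Z$, surger $Z$ along this annulus.
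\end{enumerate}
Each move reduces the number of components of $Z\cap A$ and does not decrease $\chi(Z)$. The last two create no spheres, since each new component contains a curve which is essential in $M$. So the result of each move is a competitor, and we may assume that no move applies.

In the irrational case $Z$ now meets each matched face in a single arc joining its two vertical sides. In the rational case $A$ is a pair of pants, and $Z\cap A$ has at most one circle parallel to each of its sides on $R_+$ and $R_-$, and no other circles. Since $Z$ separates these two sides, there is exactly one circle. In both cases, the intersection of $Z$ with the distinguished face is parallel in that face to its side on $R_\varepsilon$, for some $\varepsilon\in\{+,-\}$. In every other face the intersection is parallel to both sides.

Let $Z_X\subset N_X$ be $Z$ cut along $A$. By what we have just shown, $\partial Z_X$ is isotopic to $\partial R^X_\varepsilon$ within the union of the faces and the vertical boundary. Moreover,
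\begin{equation}\label{difference}
\chi(Z_X)-\chi(R^X_\varepsilon)=\chi(Z)-\chi(R_\varepsilon),
\end{equation}
since both surfaces were cut along the same number of arcs.

The branch equations have rational coefficients and a positive solution. So $B$ carries a surface $\Sigma$ with all weights at least two, and we position $\Sigma$ to contain the horizontal boundary of $N(B)$. Form $\Sigma'$ by removing $R^X_\varepsilon$ from $\Sigma$ and inserting $Z_X$ in its place. This is an embedded, co-oriented surface in $X$ whose traces are isotopic to those of $\Sigma$. In particular $[\Sigma']=[\Sigma]$.

The surface $\Sigma'$ has no sphere components. Such a sphere is not a component of $Z$ or of $\Sigma$, so it would contain a curve along which the two were joined. This curve is isotopic to a closed branch curve of $B$, contradicting~\ref{B2}. Hence $\Sigma'$ is admissible, and~\ref{B1} gives
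\[
-\chi(\Sigma')\geq x([\Sigma])=-\chi(\Sigma).
\]
By~\eqref{difference} this says that $\chi(Z)\leq\chi(R_\varepsilon)$. We have no control over the sign $\varepsilon$, but by Lemma~\ref{properties}\ref{Pd} it does not matter.
\end{proof}

\begin{remark}\label{highergenus}
For a knot of higher genus the faces may be polygons with many sides, or surfaces of positive genus. A competitor can then cross them in patterns which agree with neither $R_+$ nor $R_-$. This is the obstacle to answering Question~\ref{qgenus}.
\end{remark}

\begin{proposition}\label{taut}
The sutured manifold $N$ is taut.
\end{proposition}

\begin{proof}
Suppose that $R_+$ or $R_-$ is compressible. Push it into $N$ and compress. As it has no closed components, no sphere is created. We obtain a competitor whose Euler characteristic is larger by two, contradicting Proposition~\ref{key}.

If $R$ has a disc component, then incompressibility and irreducibility show that the component of $N$ containing it is $D^2\times I$, which is taut. Let $N'$ be the union of the remaining components, with sutures $\gamma'$ and horizontal boundary $R'_\pm$. Then
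\[
\chi_-(R'_+)=-\chi(R'_+)=-\chi(R'_-)=\chi_-(R'_-),
\]
and $R'_+$ and $R'_-$ represent the same class in $H_2(N',\gamma')$. It remains to show that they minimize $\chi_-$ in this class.

Let $Z_0$ be another representative. Cap off inessential boundary circles, and join oppositely oriented ones by annuli near $\gamma'$. This does not increase $\chi_-$, so we may assume that $\partial Z_0$ consists of one core of each annular suture. Counting intersections with $Z_0$ along paths from $R'_-$ defines a locally constant function $f\colon N'\setminus Z_0\to\Z$, which is $0$ on $R'_-$ and $1$ on $R'_+$. The frontier of $\{f\leq0\}$ is a union of components of $Z_0$. Discard its spheres and call the result $Z'$. Together with one disc in each $D^2\times I$ component of $N$, the surface $Z'$ forms a competitor. Proposition~\ref{key} now gives
\[
\chi_-(Z_0)\geq\chi_-(Z')\geq-\chi(Z')\geq-\chi(R'_+)=\chi_-(R'_+).\qedhere
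\]
\end{proof}

Every component of $N$ has an annular suture, by Lemma~\ref{properties}\ref{Pb}. Let $N_0$ be the component containing $P$. We now check the remaining hypothesis of Theorem~\ref{gabaifill}.

\begin{lemma}\label{cobordism}
Every $I$-cobordism from $P$ in $N_0$ is a product.
\end{lemma}

\begin{proof}
Let $V$ be such a cobordism, from $P$ to a torus $T$, and let $E$ be the closure of $M\setminus V$. Then $E$ contains $U$. Since $E\subset S^3$ has boundary $T$, it is either a solid torus or the exterior of a non-trivial knot.

Suppose that $E$ is a solid torus, with core $c$. The longitude of $K$ is non-zero in $H_1(V)$, so $\operatorname{lk}(K,c)\neq0$. Hence every loop in $E$ having zero linking number with $K$ is null-homotopic in $E$. This applies to the essential curve of $S$ given by Lemma~\ref{properties}\ref{Pa}, which contradicts the incompressibility of $S$.

So $E$ is the exterior of a non-trivial knot. Then $K$ lies in the complementary solid torus, with winding number $k\neq0$ because its longitude is non-zero in $H_1(V)$. The torus $T$ is incompressible in $M$, so we may isotope $S$ to meet it in curves which are essential in both surfaces. Now $\chi(S\cap E)\leq-|k|$, and every component of $S\cap V$ has $\chi\leq0$. As $\chi(S)=-1$, we find that $|k|=1$ and that the component of $S\cap V$ containing $\partial S$ is an annulus. Thus $K$ is isotopic in the solid torus to a curve on $T$ with winding number one. It is therefore a core, and $V$ is a product.
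\end{proof}

\section{Applications}\label{applications}

The following lemma converts a taut complement into a taut foliation.

\begin{lemma}\label{extend}
Let $Y=M\cup_PV$ be a rational homology sphere. If the sutured manifold $N_Y=N\cup_PV$ is taut, then $Y$ has a foliation without compact leaves. In particular, $Y$ has a taut foliation.
\end{lemma}

\begin{proof}
Split $U$ along its finitely many inner leaves $W$. The foliation of $U$ becomes a co-oriented lamination $\Lambda$ of $Y$. Its complement consists of $N_Y$ together with the products $W\times I$, which are attached along all the annular sutures. By Lemma~\ref{properties}\ref{Pb}, no leaf of $\Lambda$ is compact.

Foliate each component of $N_Y$ using Theorem~\ref{gabaifol}. This prescribes a holonomy homeomorphism of $I$ along each boundary circle of each $W$. By Lemma~\ref{properties}\ref{Pc}, $W$ is a connected non-compact surface with finitely many boundary circles. It therefore deformation retracts onto a graph containing these circles as disjoint subgraphs. So the prescribed holonomies extend to a representation of $\pi_1(W)$, and we foliate $W\times I$ by its suspension. Together with $\Lambda$, these pieces form a co-oriented foliation of $Y$.

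A leaf which meets $W\times I$ contains a covering space of $W$, so it is non-compact. Hence a compact leaf $L$ would lie in the interior of $N_Y$. Since $b_1(Y)=0$, the surface $L$ separates $Y$. Since $U$ is connected, all of $\partial N_Y$ lies on one side of $L$. A transversal can cross $L$ in only one direction. So $L$ meets no closed transversal, and no transverse arc with endpoints on $\partial N_Y$. This contradicts Theorem~\ref{gabaifol}.

Finally, every non-compact leaf in a closed manifold meets a closed transversal, so the foliation is taut.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{taut}, Lemma~\ref{cobordism} and Theorem~\ref{gabaifill}, the sutured manifold $N(\alpha)$ is taut for all but at most one slope $\alpha$. It is not taut when $\alpha$ is the meridian. Otherwise Lemma~\ref{extend} would give a foliation of $S^3$ without compact leaves, contradicting Novikov's theorem~\cite{Novikov}. Hence $N(r)$ is taut for every $r\in\Q$. For $r\neq0$ the result now follows from Lemma~\ref{extend}. The case $r=0$ is due to Gabai~\cite{GabaiIII}.
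\end{proof}

\begin{proof}[Proof of Theorem~\ref{gluing}]
If $b_1(Y)>0$ then Gabai's theorem applies, so assume that $b_1(Y)=0$. Write $Y=M\cup_PV$. The torus $P$ is incompressible on both sides and $V$ is irreducible. By Lemma~\ref{extend} it is enough to show that $N_Y=N\cup_PV$ is taut.

Innermost disc arguments along $P$ show that $N_Y$ is irreducible and that $R$ is incompressible in $N_Y$. Let $Z\subset N_Y$ be a surface which minimizes $\chi_-$ in the class of $R$, relative to the annular sutures. We may assume that $Z$ is incompressible and meets $P$ in curves which are essential in both $Z$ and $P$. Then no piece of $Z$ cut off by $P$ is a disc, so $\chi_-(Z)\geq\chi_-(Z\cap N)$. The surface $Z\cap N$ represents the class of $R$ in $H_2(N,\gamma)$, because $P$ is part of $\gamma$. Proposition~\ref{taut} therefore gives $\chi_-(Z\cap N)\geq\chi_-(R)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{satellite}]
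Write $Y=S^3_r(K')=M\cup_PV$, where $M$ is the exterior of the companion and $V$ is obtained by surgery on $K'$ in the companion solid torus. If $V$ is reducible, then by Scharlemann~\cite{Scharlemann} the knot $K'$ is a cable and $r$ is the cabling slope. In that case $Y$ is reducible, which we have excluded.

So $V$ is irreducible. If $\partial V$ is incompressible, we apply Theorem~\ref{gluing}. Otherwise $V$ is a solid torus and $Y$ is a Dehn filling of $M$. This filling is not the meridional one, since $Y\neq S^3$ by Gordon-Luecke~\cite{GL}. Theorem~\ref{main} then applies.
\end{proof}

\end{document}
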